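\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\def\IR{\mathbb R}
\def\mc{\mathcal}
\def\ee{\mathbf e}
\def\epsilon{\varepsilon}

\begin{document}

\title[A variational principle for Fourier dimension]{A Variational Principle for the Fourier Dimension of Level Sets in Planar Repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\Lambda,f)$ be the repeller defined by finitely many smooth contractions of a disc with disjoint images. We prove that for almost every such system, every continuous $\varphi:\Lambda\to\IR$ and every $\alpha$ in the interior of the spectrum, the set
\[
\Big\{x\in\Lambda:\lim_{n\to\infty}\frac1n\sum_{i=0}^{n-1}\varphi(f^ix)=\alpha\Big\}
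\]
is a Salem set, whose dimension is given by a conditional variational principle. In particular, $\Lambda$ is a Salem set. No conformality, domination or bunching is assumed. As an application, we treat all projections and sums of the level sets. We also show that the Salem property fails on an open set of systems in every dimension greater than two.
\end{abstract}
\maketitle

\section{Introduction}

For a continuous map $f$ of a compact metric space and a continuous function $\varphi$, multifractal analysis asks for the size of the level sets
\[
X(\varphi,\alpha)=\Big\{x:\lim_{n\to\infty}\frac1n\sum_{i=0}^{n-1}\varphi(f^ix)=\alpha\Big\}.
\]
When $f$ has specification, Takens and Verbitskiy \cite{TV} computed their topological entropy and Thompson \cite{Th} their topological pressure. For conformal repellers, Bowen's equation then gives their Hausdorff dimension. We consider smooth Cantor repellers in the plane, which are in general not conformal. Our main result (theorem \ref{main}) is that for almost every such repeller,
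\begin{equation}\label{vp}
\dim_F X(\varphi,\alpha)=\dim_H X(\varphi,\alpha)=\sup\Big\{\dim_L\mu:\mu\in\mc M_f,\ \int\varphi\,d\mu=\alpha\Big\},
\end{equation}
where $\dim_F$ is Fourier dimension and $\dim_L$ is Lyapunov dimension. There are two reasons to use Fourier dimension here. It is a lower bound for Hausdorff dimension, so it settles the non-conformal dimension problem for the level sets. It also carries geometric information which pressure cannot detect, such as the size of every projection.

Falconer \cite{Fa} and Zhang \cite{Zh} bounded the Hausdorff dimension of non-conformal repellers from above by a sub-additive pressure formula. Equality for typical parameters is known for randomly perturbed self-affine sets \cite{JPS} and for certain transversal families \cite{FS}. Li, Pan, Tong and Xu \cite{LPTX} have recently proved exact formulae for non-linear planar systems, and we claim no novelty for the value of $\dim_H\Lambda$. Birkhoff spectra of planar self-affine sets are computed in \cite{BJKR}.

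Sets whose Fourier and Hausdorff dimensions agree are called Salem sets. Random examples go back to Salem \cite{Sal}; see also Bluhm \cite{Bl}. Ekstr\"om \cite{Ek} studied images under random diffeomorphisms, with a Fourier exponent which deteriorates as the smoothness increases. For repellers, non-linearity is known to give polynomial Fourier decay in many cases \cite{Kau,JS,BD,ARW,BKS}, but these methods do not reach the optimal exponent. The survey \cite{Sah} reports numerical evidence, due to Wormell, that the optimal exponent may hold for a non-linear Cantor set on the line. We know of no earlier published result that attains it for a non-conformal repeller.

The main difficulty is that a cylinder set is long and thin, so all its points have nearly the same phase at a frequency normal to its long axis. We show that the cylinders bend, and that in the plane the bending exactly makes up for any amount of non-conformality. In higher dimensions it does not.

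Like \cite{Sal,Bl,Ek}, we estimate high moments of a random Fourier transform. Here the randomness lies in the map, so the same random variables act at every iterate. We overcome this by marking each stage of a Moran construction, of the kind used in \cite{TV,Th}, so that each stage responds to its own perturbations. Localised perturbations along non-recurrent pieces of orbit were used by Kaloshin and Hunt \cite{KH}. Our passage to a uniformly dominated subsystem is in the spirit of Cao, Pesin and Zhao \cite{CPZ}.

In \S\ref{prelim} we give the definitions. In \S\ref{results} we state and prove the main theorem. In \S\ref{appl} we apply it to projections and sums. In \S\ref{higher} we give the counterexample in higher dimensions.

\section{Preliminaries}\label{prelim}

\subsection{Repellers and Lyapunov dimension}
Let $D\subset\IR^2$ be the closed unit disc and fix $m\ge2$. Let $\mc G$ be the set of $m$-tuples $G=(g_1,\dots,g_m)$ of $C^\infty$ embeddings $D\to\operatorname{int}D$ with disjoint images and $\|Dg_i\|<1$. It is open in $C^\infty(D,\IR^2)^m$. For an integer $L\ge2$, put $\theta=1-1/L$. Let $\mc G_L\subset\mc G$ be the open set on which $\|Dg_i\|<\theta$, $\|g_i\|_{C^2}<L$, each $g_i^{-1}$ has Lipschitz constant less than $L$, and the images are more than $1/L$ apart. These sets exhaust $\mc G$.

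Let $\sigma$ be the shift on $\Sigma=\{1,\dots,m\}^{\mathbb N}$. For a word $u=u_1\cdots u_n$ write $|u|=n$ and $g_u=g_{u_1}\circ\dots\circ g_{u_n}$. The \emph{multiplier} of $u$ is the derivative of $g_u$ at its fixed point. Let $\pi x=\lim_n g_{x|n}(0)$ and $\Lambda=\pi\Sigma$. The map $f$ which equals $g_i^{-1}$ on $g_i\Lambda$ is conjugate to $\sigma$ by $\pi$. We identify their functions and their invariant probability measures, and denote the set of the latter by $\mc M_f$.

Put $A_n(x)=Dg_{x|n}(\pi\sigma^nx)$. For $\mu\in\mc M_f$, not necessarily ergodic, define $0<\chi_1\le\chi_2$ by
\[
\chi_1(\mu)=-\lim_{n\to\infty}\frac1n\int\log\|A_n\|\,d\mu,\qquad \chi_1(\mu)+\chi_2(\mu)=-\int\log|\det A_1|\,d\mu .
\]
Like the entropy $h_\mu$, these are integrals over the ergodic decomposition. The \emph{Lyapunov dimension} is
\[
\dim_L\mu=\min\Big\{\frac{h_\mu}{\chi_1},\ 1+\frac{h_\mu-\chi_1}{\chi_2}\Big\}.
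\]
It is at most $2$ by Ruelle's inequality. The next lemma replaces bounded distortion; compare \cite{Ka}.

\begin{lemma}\label{tempered}
Let $\mu$ be ergodic. For $\mu$-almost every $x$, uniformly in $y\in D$,
\begin{gather*}
\|Dg_{x|n}(y)\|=e^{-\chi_1n+o(n)},\qquad \|D^2g_{x|n}(y)\|\le e^{-\chi_1n+o(n)},\\
|\det Dg_{x|n}(y)|=e^{-(\chi_1+\chi_2)n+o(n)}.
\end{gather*}
\end{lemma}
\begin{proof}
Let $\psi=N^{-1}\log\|A_N\|$. Cut a subword $x_{t+1}\cdots x_{t'}$ into blocks of length $N$ in each of the $N$ possible ways, and average. Since orbits converge exponentially,
\[
\log\|Dg_{x_{t+1}\cdots x_{t'}}(y)\|\le\sum_{j=t}^{t'-1}\psi(\sigma^jx)+O_N(1).
\]
By Birkhoff's theorem, and since $N$ is arbitrary, the left side is at most $-\chi_1(t'-t)+o(n)$, uniformly for $0\le t\le t'\le n$. This gives the upper bound for $Dg_{x|n}$, and the chain rule gives the bound for $D^2g_{x|n}$.

For the lower bound, fix a small $\gamma>0$ and write $x|n=uv$ with $|v|=[\gamma n]$. The points $g_v(y)$ and $\pi\sigma^{|u|}x$ are within $2\theta^{|v|}$ of each other. By Kingman's theorem and the bound for $D^2g_u$, we have $\|Dg_u(g_vy)\|\ge e^{-\chi_1|u|-o(n)}$. The word $v$ costs a factor of at most $L^{\gamma n}$, and $\gamma$ is arbitrary. The determinant is handled by Birkhoff's theorem.
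\end{proof}

\subsection{Fourier dimension}
Write $\ee(t)=\exp(-2\pi\sqrt{-1}\,t)$ and $\widehat\nu(\xi)=\int\ee(\xi\cdot y)\,d\nu(y)$.
\begin{definition}
For a Borel set $E\subset\IR^d$, $\dim_FE$ is the supremum of those $s\in[0,d]$ for which some compact subset of $E$ supports a probability measure $\nu$ with $\widehat\nu(\xi)=O(|\xi|^{-s/2})$. We call $E$ a Salem set if $\dim_FE=\dim_HE$.
\end{definition}
One always has $\dim_FE\le\dim_HE$; see \cite{Ma}.

\subsection{The multifractal spectrum}
Let $\mc L_\varphi=\{\int\varphi\,d\mu:\mu\in\mc M_f\}$, a compact interval. If it is a single point $\alpha$, then $X(\varphi,\alpha)=\Lambda$, and we regard $\alpha$ as an interior point. Write $P_Z$ for the Pesin--Pitskel pressure on a set $Z$. Since $f$ has specification, the following applies.
\begin{proposition}[Thompson \cite{Th}]\label{thompson}
For continuous $\varphi,\psi$ and $\alpha\in\mc L_\varphi$,
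\[
P_{X(\varphi,\alpha)}(\psi)=\sup\Big\{h_\mu+\int\psi\,d\mu:\mu\in\mc M_f,\ \int\varphi\,d\mu=\alpha\Big\}.
\]
\end{proposition}

\subsection{Almost every system}\label{probe}
Fix a smooth function $\eta$ which equals $1$ on the unit disc and vanishes outside the disc of radius $2$. Fix a smooth probability density $\varrho$ supported in $[-1,1]$, and let $\epsilon_r=r^{-r}$. Let $P_{r,i,z}:\IR^2\to\IR^2$ be polynomial maps of degree at most two whose coefficients are all independent with density $\varrho$. Given $\bar G\in C^\infty(D,\IR^2)^m$, put
\begin{equation}\label{random}
g_i(y)=\bar g_i(y)+\sum_{r\ge1}\epsilon_r\sum_{z\in2^{-r}\mathbb Z^2}\eta(2^r(y-z))P_{r,i,z}(y-z).
\end{equation}
The series converges in $C^\infty$ and ranges over a compact set.

\begin{definition}
A property holds for almost every $G\in\mc G$ if it holds off a Borel set $\mc E\subset\mc G$ such that, for every $\bar G$, the random system \eqref{random} lies in $\mc E$ with probability zero.
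\end{definition}
Such a property is prevalent in the sense of Hunt, Sauer and Yorke \cite{HSY}, and in particular holds densely. The exceptional sets below are defined by countably many Borel conditions on $G$. We fix $\bar G$ from now on, so that all derivatives of the $g_i$ are uniformly bounded.

Fixing all the polynomials except those of scale $r$ leaves a compact set of systems, which we call an \emph{$r$-fibre}. Its $C^\infty$ diameter tends to $0$ as $r\to\infty$. Thus, to apply the Borel--Cantelli lemma on an open set $\mc H$, it is enough to bound conditional probabilities on fibres contained in $\mc H$, along scales tending to infinity.

\begin{lemma}\label{fresh}
Consider an $r$-fibre contained in $\mc G_L$ and sequences $x^1,\dots,x^k\in\Sigma$. Let $c$ be a word with $L^{-|c|}>3\cdot2^{-r}$ which occurs exactly once in these sequences taken together. Suppose $x^1=uix'$, where $i$ is a symbol and $x'$ begins with $c$. Let $y=\pi x'$, let $z$ be the nearest point of $2^{-r}\mathbb Z^2$ (ties are broken by a fixed rule), and let $P=P_{r,i,z}$.

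Changing $P$ does not change the points $\pi\sigma^tx^l$ with $l\ge2$, or with $l=1$ and $t>|u|$. Nor does it change the germs of the maps at those of these points which differ from $y$. Moreover, near $y$,
\[
g_{ui}=g^0_u\circ\big(g_i^0+\epsilon_rP(\cdot-z)\big),
\]
where $G^0$ is the system obtained by setting $P=0$.
\end{lemma}
\begin{proof}
For every system in the fibre, each of the other points $\pi\sigma^tx^l$ is at distance at least $L^{-|c|}$ from $\pi x'$, because $\sigma^tx^l$ does not begin with $c$. So these points lie outside the support of the term containing $P$. After $P$ is changed, the points listed in the lemma still satisfy their defining relations, whose solution is unique. They are therefore unchanged, and $y$ is among them. The remaining points of the orbit of $x^1$ may move, but they stay outside the support. Finally, $\eta(2^r(\cdot-z))=1$ near $y$.
\end{proof}

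We say that $P$ is \emph{attached} to $c$. Since $z$ does not depend on $P$, we may condition on $z$ and on all the other polynomials without changing the law of $P$. The same holds jointly for several words, each occurring exactly once. Put $b=P(y-z)$, $B=DP(y-z)$ and $\epsilon=\epsilon_r$. Then
\begin{equation}\label{jet}
g_{ui}(y)=g^0_u(y_0+\epsilon b),\qquad Dg_{ui}(y)=Dg_u^0(y_0+\epsilon b)(A_0+\epsilon B),
\end{equation}
where $y_0=g_i^0(y)$ and $A_0=Dg^0_i(y)$. The law of $(b,B)$ is bounded by a constant times Lebesgue measure on a fixed box. For Lebesgue measure on the matrices $B$ in this box, any nonzero vectors $\zeta,\zeta'$ and $0<\beta<1$,
\begin{equation}\label{spread}
\begin{split}
\big|\{B:|\zeta'\cdot(A_0+\epsilon B)\zeta|\le\tau\}\big|&\le C\tau\,(\epsilon|\zeta||\zeta'|)^{-1},\\
\int|\zeta'\cdot(A_0+\epsilon B)\zeta|^{-\beta}\,dB&\le C_\beta(\epsilon|\zeta||\zeta'|)^{-\beta}.
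\end{split}
\end{equation}

\section{Results}\label{results}

\begin{theorem}\label{main}
For almost every $G\in\mc G$, formula \eqref{vp} holds for every continuous $\varphi:\Lambda\to\IR$ and every $\alpha$ in the interior of $\mc L_\varphi$.
\end{theorem}
Taking $\varphi=0$, we see that $\Lambda$ is a Salem set for almost every $G$. The exceptional set does not depend on $\varphi$ or $\alpha$. We do not treat the endpoints of a non-degenerate interval $\mc L_\varphi$.

\subsection{Upper bound on $\dim_HX(\varphi,\alpha)$}
This part holds for every $G$. We combine proposition \ref{thompson} with Zhang's covering argument \cite{Zh}. Suppose $s\le2$ exceeds the supremum in \eqref{vp}. Put $\omega_s(A)=\|A\|^s$ if $s\le1$, and $\omega_s(A)=\|A\|^{2-s}|\det A|^{s-1}$ if $s>1$. This function is submultiplicative.

Fix $N$. If $|u|=N$ and $E\subset D$ has diameter $d_0\le r_0(N)$, then $g_uE$ lies in a translate of the image under $Dg_u(y)$ of the disc of radius $2d_0$, for any $y\in E$. Cover this ellipse by sets whose diameter is $d_0$ times one of the singular values. We obtain, for the Hausdorff content $\mc H^s_{r_0}$ and every $E\subset D$,
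\[
\mc H^s_{r_0}(g_uE)\le C_0\sup_{y}\omega_s(Dg_u(y))\,\mc H^s_{r_0}(E),
\]
with $C_0\ge1$ absolute. Let $\psi_N(x)=N^{-1}\log\big(C_0\sup_y\omega_s(Dg_{x|N}(y))\big)$. Cutting $x|n$ into blocks of length $N$ and averaging over the $N$ offsets gives
\begin{equation}\label{content}
\mc H^s_{r_0}(g_{x|n}D)\le C_N\exp\sum_{j<n}\psi_N(\sigma^jx).
\end{equation}

The functions $\mu\mapsto h_\mu+\int\psi_N\,d\mu$ are upper semicontinuous and decrease along $N=2^j$. By lemma \ref{tempered}, their limit is $h_\mu-s\chi_1$ if $s\le1$, and $h_\mu-\chi_1-(s-1)\chi_2$ if $s>1$. This is negative on the compact set $\{\mu:\int\varphi\,d\mu=\alpha\}$. Hence for some $N$ the supremum over this set is negative, and $P_{X(\varphi,\alpha)}(\psi_N)<0$. So $X(\varphi,\alpha)$ has covers by cylinders for which the sum of the right sides of \eqref{content} is arbitrarily small. Thus $\dim_HX(\varphi,\alpha)\le s$.

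\subsection{Lower bound on $\dim_FX(\varphi,\alpha)$}
We first prove three properties of almost every system. From them we build a dominated subsystem with curved cylinders, and inside it a fractal $F\subset X(\varphi,\alpha)$. We then estimate the Fourier transform of the natural measure on $F$.

\begin{lemma}\label{hyp}
For almost every $G$, some word $v_0$ has a multiplier whose eigenvalues are real and of distinct moduli.
\end{lemma}
\begin{proof}
Let $p$ be the fixed point of $g_1$ and $A=Dg_1(p)$. If $\eta(2^r(\cdot-z))=1$ near $p$, the constant and linear coefficients of $P_{r,1,z}$ are smooth functions of $(p,A)$ and the remaining coefficients. So the law of $A$ is absolutely continuous. Almost surely, either $v_0=1$ will do, or $A$ is a multiple of an irrational rotation for a suitable inner product.

In the second case, $\|A^n\|\|A^{-n}\|$ is bounded, so $H(y)=\lim A^{-n}Dg_1^n(y)$ exists uniformly and is invertible. Given $g_1$, the pair $(g_2(p),Dg_2(p))$ has an absolutely continuous law. Hence almost surely $Q=H(g_2p)Dg_2(p)$ is not a similarity. By polar decomposition, there is a rotation $R$ such that $RQ$ has real eigenvalues of distinct moduli. The multiplier of $1^n2$ is $A^n(Q+o(1))$, so a suitable large $n$ will do.
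\end{proof}

\begin{lemma}\label{trans}
For almost every $G$, every $\delta\in(0,1)$ and all large $N$, the following holds. For every word $u$ with $1\le|u|\le N$, every $y\in\Lambda$ and every unit vector $\zeta$, there is a word $c$ of length $\ell=\lceil\sqrt N\rceil$ with
\[
|Dg_{uc}(y)\zeta|\ge e^{-\delta N}\inf_{y'\in D}\|Dg_u(y')\|.
\]
\end{lemma}
\begin{proof}
Fix $L$ and a rational $\delta$. The infimum is at least $L^{-N}$. So it is enough to prove the inequality, with an extra factor $2$, for $y=\pi(v1^\infty)$ with $|v|=C_1N$ and for $\zeta$ in an $e^{-C_1N}$-net, where $C_1=C_1(L)$ is large. There are $e^{O(N)}$ triples $(u,v,\zeta)$.

Fix a triple and an integer $K$. For large $N$, there are words $c_1,\dots,c_K$ of length $\ell$, each occurring exactly once in the sequences $uc_jv1^\infty$ taken together. Indeed, for a uniformly random choice, a given extra occurrence has probability at most $m^{-\ell}$, and there are $O(K^2N)$ possibilities.

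Work on an $r$-fibre in $\mc G_L$, with $r=O(\ell)$ large enough for lemma \ref{fresh}. Then $\epsilon_r=e^{-o(N)}$. Let $E_j$ be the event that
\[
|Dg_{uc_j}(y)\zeta|<2e^{-\delta N}\|Dg_u(g_{c_j}y)\|.
\]
It does not depend on the polynomials attached to the other $c_{j'}$. Apply \eqref{jet} to the polynomial attached to $c_j$, and fix $b$. The vector on the left is $A(A_0+\epsilon B)Dg_{c_j}(y)\zeta$ for a fixed matrix $A$, and the norm on the right is at most $\|A\|$. Pair with the top output direction of $A$ and use \eqref{spread}. The conditional probability of $E_j$ is at most $Ce^{-\delta N}L^\ell/\epsilon\le e^{-\delta N/2}$. So all the $E_j$ occur with probability at most $e^{-K\delta N/2}$. Take $K$ large and apply Borel--Cantelli.
\end{proof}

A curve with unit tangent $\zeta$ and curvature $\kappa$ is mapped by $g$ to a curve with curvature
\begin{equation}\label{curv}
\frac{\kappa\det Dg+Dg\,\zeta\wedge D^2g(\zeta,\zeta)}{|Dg\,\zeta|^3}.
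\end{equation}
Suppose the multiplier of $w$ has real eigenvalues with $|\lambda_2|<|\lambda_1|^2$. By \eqref{curv}, $g_w$ fixes a unique $2$-jet of an unparametrised curve through its fixed point, tangent to the $\lambda_1$-eigenvector. Call this jet $\mathbf j_w$.

\begin{lemma}\label{bend}
For almost every $G$, every such $w$ and every symbol $i$ different from the last symbol of $w$, the jet $g_{ii}(\mathbf j_w)$ has nonzero curvature.
\end{lemma}
\begin{proof}
The word $c=iww$ occurs exactly once in $iiw^\infty$. For large $r$, the polynomial attached to $c$ does not affect $g_i(\mathbf j_w)$. Fix its value and its derivative at $\pi(iw^\infty)$. By \eqref{curv}, the curvature in question is a non-constant affine function of its quadratic coefficients.
\end{proof}

\subsection{Construction of the special sets $\mc W_\pm$}
By a cone we mean a closed double sector in $\IR^2$ with non-empty interior, other than $\IR^2$.

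\begin{proposition}\label{sub}
Let $G$ satisfy lemmas \ref{hyp} and \ref{trans}. There are a closed disc $U\subset D$ and a cone $\mc C$ with the following property. Given $\mu\in\mc M_f$, a continuous $\varphi$ and $\delta>0$, there are arbitrarily large $N$ and sets $\mc V$ of at least $e^{(h_\mu-\delta)N}$ words of length $N$ such that each $w\in\mc V$ satisfies:
\begin{enumerate}
\item $g_wU\subset\operatorname{int}U$, and for $y\in U$, $Dg_w(y)$ maps $\mc C\setminus\{0\}$ into $\operatorname{int}\mc C$;
\item for $y\in U$ and unit vectors $\zeta\in\mc C$,
\begin{equation}\label{rates}
\begin{gathered}
e^{-(\chi_1+\delta)N}<|Dg_w(y)\zeta|\le\|Dg_w(y)\|<e^{-(\chi_1-\delta)N},\\
\big|\log|\det Dg_w(y)|+(\chi_1+\chi_2)N\big|<\delta N,
\end{gathered}
\end{equation}
where $\chi_j=\chi_j(\mu)$;
\item $|N^{-1}\sum_{j<N}\varphi(\sigma^jx)-\int\varphi\,d\mu|<\delta$ whenever $x$ begins with $w$.
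\end{enumerate}
\end{proposition}
\begin{proof}
Let $g=g_{v_0}$. Let $p$ be its fixed point, and let $e_1,e_2$ be unit eigenvectors of $Dg(p)$ with $|\lambda_1|>|\lambda_2|$. Put $\mc C=\{a_1e_1+a_2e_2:|a_2|\le|a_1|\}$. Let $U$ be a small disc centred at $p$ on which $Dg$ preserves $\mc C$. The matrices $Dg(g^ty)$ converge exponentially to $Dg(p)$. So there is $\theta_0<1$ such that, uniformly on $D$:
\begin{itemize}
\item $|g^M(y)-p|=O(\theta_0^M)$, $\|Dg^M\|\asymp|\lambda_1|^M$ and $\|D^2g^M\|=O(M|\lambda_1|^M)$;
\item the $e_2$-component of $Dg^M$ is $O(\theta_0^M|\lambda_1|^M)$.
\end{itemize}
Also $|Dg^M(y)\zeta|\asymp|\lambda_1|^M$ for $y\in U$ and unit $\zeta\in\mc C$.

Suppose first that $\mu$ is ergodic. By the theorems of Shannon--McMillan--Breiman, Birkhoff and Egorov, there are at least $e^{h_\mu n-o(n)}$ words $u$ of length $n$ which satisfy the estimates of lemma \ref{tempered} uniformly, and along which the average of $\varphi$ is $\int\varphi\,d\mu+o(1)$. Fix a small $\gamma>0$ and put $M=\lceil\gamma n\rceil$ and $K=|\lambda_1|^Me^{-\chi_1n}$.

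Apply lemma \ref{trans} first to $u$ and $(p,e_1)$, and then to $v_0^M$ and the resulting point and direction. We obtain words $c',c$ of length $\lceil\sqrt n\rceil$ such that $v=v_0^Mcuc'$ satisfies
\[
|Dg_v(p)e_1|\ge Ke^{-o(n)}.
\]
On $D$, both $\|Dg_v\|$ and $\|D^2g_v\|$ are at most $Ke^{o(n)}$, and the $e_2$-component of $Dg_v$ is at most $\theta_0^MKe^{o(n)}$.

Let $w=vv_0^M$. For $y\in U$ and unit $\zeta\in\mc C$, the map $g^M$ moves $y$ to within $O(\theta_0^M)$ of $p$, and the direction of $\zeta$ to within $O(\theta_0^M)$ of $\pm e_1$. So $Dg_w(y)\zeta$ is a multiple, comparable in modulus to $|\lambda_1|^M$, of
\[
Dg_v(p)e_1+O(\theta_0^MKe^{o(n)}).
\]
This vector has length $Ke^{o(n)}$ and an exponentially smaller $e_2$-component. This proves (1) for large $n$. The words $w$ are distinct, have equal length, and differ from $u$ by $O(\gamma n)$ symbols. So (2), (3) and the cardinality bound hold when $\gamma$ is small.

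For general $\mu$, choose a rational convex combination of finitely many ergodic measures whose entropy, exponents and integral of $\varphi$ are close to those of $\mu$. Concatenate words from the corresponding sets in these proportions. Property (1) is preserved, and by (1) the bounds in (2) multiply.
\end{proof}

\begin{definition}
A \emph{scheme} consists of:
\begin{itemize}
\item an integer $L$ and a non-empty open set $\mc H\subset\mc G_L$, taken from a fixed countable base;
\item positive rationals $h$, $\chi_1\le\chi_2$, $\delta<1/(2L)$ and $\beta<1$, with $\beta\chi_1\le h$;
\item a word $w_0$ of length $N\ge2$, and sets $\mc W_\pm$, each of at least $e^{hN}$ words of length $N$, none of which is a subword of $w_0^\infty$;
\item a word $u_0=iiw_0^M$.
\end{itemize}
Put $\mc W=\mc W_+\cup\mc W_-\cup\{w_0\}$. We require that there be closed discs $U'\subset\operatorname{int}U$, a cone $\mc C$ and $\kappa_0>0$ such that, for all $G\in\mc H$:
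\begin{enumerate}
\item[(S1)] each $w\in\mc W$ satisfies $g_wU\subset U'$, $Dg_w\,\mc C\subset\mc C$ on $U$, and \eqref{rates};
\item[(S2)] if $\chi_2>2\chi_1+10\delta$, then for all $q\ge0$ and $w_1,\dots,w_q\in\mc W$, the map $g_{u_0w_1\cdots w_q}$ takes each segment in $U$ with direction in $\mc C$ to a curve with $|\kappa|\ge\kappa_0$.
\end{enumerate}
The \emph{exponent} of the scheme is $s=\beta+(h-\beta\chi_1)/\chi_2$.
\end{definition}
There are countably many schemes. Let $\nu_\pm\in\mc M_f$ be the measures obtained by concatenating independent uniformly chosen words of $\mc W_\pm$ and averaging over $N$ shifts.

\begin{lemma}\label{scheme}
Let $G\in\mc G_L$ satisfy lemmas \ref{hyp}--\ref{bend}. Let $\alpha$ be interior to $\mc L_\varphi$, and let $\mu\in\mc M_f$ satisfy $h_\mu>0$ and $\int\varphi\,d\mu=\alpha$. There are schemes with this $L$ and with $G\in\mc H$ for which $\delta$ and $|s-\dim_L\mu|$ are arbitrarily small and
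\[
\int\varphi\,d\nu_-\le\alpha\le\int\varphi\,d\nu_+.
\]
\end{lemma}
\begin{proof}
Mix $\mu$ with small multiples of other measures to get $\mu_\pm$ with $\int\varphi\,d\mu_-<\alpha<\int\varphi\,d\mu_+$. (If $\mc L_\varphi$ is a point, take $\mu_\pm=\mu$.) Apply proposition \ref{sub} to $\mu_\pm$ with a very small tolerance, and concatenate to make the two lengths equal and large. Choose one of the words to be $w_0$, and discard the at most $N$ words which are subwords of $w_0^\infty$. Take $h,\chi_1,\chi_2$ close to the values for $\mu$, and $\beta$ slightly less than $\min\{1,h/\chi_1\}$. Then $s$ is close to $\dim_L\mu$, and (S1) holds near $G$.

Suppose $\chi_2>2\chi_1+10\delta$. By \eqref{rates}, for $w\in\mc W$ the coefficient of $\kappa$ in \eqref{curv} has modulus at most $e^{-6\delta N}$. So for large $K$, the compact set $\mc K$ of $2$-jets with base point in $U$, tangent in $\mc C$ and $|\kappa|\le K$ is preserved by all these $g_w$, for all systems near $G$. The images $g_{w_0}^M\mc K$ shrink to $\mathbf j_{w_0}$. By lemma \ref{bend}, for suitable $i$ and large $M$ the curvature is bounded away from zero on $g_{u_0}\mc K$. This is an open condition, so (S2) holds near $G$.
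\end{proof}

\subsection{Construction of the fractal $F$}
Fix a scheme and a word $w_*\in\mc W_+$. By the ergodic theorem, we can fix sets $T_\pm(q)\subset\mc W_\pm^q$, containing at least half of the words, whose empirical measures converge uniformly to $\nu_\pm$ as $q\to\infty$. Given integers $0\le q_j\le j^2$, define the set of \emph{blocks of level $j$} by
\[
\mc A_j=\big\{w_*\,w_0^{M+3j}\,v_+v_-:\ v_+\in T_+(q_j),\ v_-\in T_-(j^2-q_j)\big\}.
\]
Let $\mc T_j=\mc A_1\cdots\mc A_j$, with $\mc T_0$ consisting of the empty word. The words of $\mc T_j$ have a common length $t_j$, which is comparable to $j^3$. Let
\[
F=\{\pi(u_0a_1a_2\cdots):a_j\in\mc A_j\},
\]
and let $\nu_F$ be the image on $F$ of the product $\nu$ of the uniform measures on the $\mc A_j$. For $a\in\mc T_j$,
\begin{equation}\label{mass}
\nu(a)\le e^{-ht_j+O(j^2)}.
\end{equation}
If $q_j/j^2\to\lambda$, then every point of $F$ is generic for $\lambda\nu_++(1-\lambda)\nu_-$. This is because $t_{j+1}/t_j\to1$ and the markers $w_0^{M+3j}$ occupy a vanishing proportion of each block.

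\begin{lemma}\label{marker}
A block of level $j$ can occur in a sequence $u_0a_1\cdots a_{j'}w_0^\infty$ only as the block $a_j$, in its proper position.
\end{lemma}
\begin{proof}
Call a maximal subword which is also a subword of $w_0^\infty$ a run. No run contains a word of $\mc W_\pm$. So the runs of length at least $3N$ are the initial one, the infinite final one, and one around each marker. The initial run is shorter than $(M+3)N$. The run around a marker of level $j$ lies strictly inside its block, and its length is in $[(M+3j)N,(M+3j+2)N)$. It therefore determines both the level and the position of the block.
\end{proof}

\begin{proposition}\label{decay}
There is $C=C(L,m)$ such that for every scheme, almost every $G\in\mc H$ and every sequence $(q_j)$,
\[
|\widehat{\nu_F}(\xi)|\le|\xi|^{-s/2+C\delta}+O(|\xi|^{-2})\qquad\text{as }|\xi|\to\infty.
\]
\end{proposition}

The next two subsections prove this. Given a large $\xi$, let $J$ be the least integer with $\theta^{t_J}\le|\xi|^{-3}$, and put $n=t_J$. Then $n\asymp\log|\xi|$, with constants depending only on $L$. Let $p=\pi(w_0^\infty)$. We have $\widehat{\nu_F}(\xi)=X(\xi)+O(|\xi|^{-2})$, where
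\[
X(\xi)=\sum_{a\in\mc T_J}\nu(a)\,\ee\big(\xi\cdot g_{u_0a}(p)\big).
\]
We work on an $r$-fibre contained in $\mc H$. Here $r$ is a multiple of $J^2$, large enough that lemma \ref{fresh} applies to all blocks of level at most $J$. Then $\epsilon=\epsilon_r=e^{-o(n)}$.

We write $A\lesssim B$ if $A\le e^{C\delta n}B$ for all large $J$, where $C$ depends only on $L$ and $m$. How large $J$ must be may depend on the scheme, on $\bar G$ and on the order $k$ of the moments below. It does not depend on $\xi$, $(q_j)$ or the fibre. Factors $e^{o(n)}$ are absorbed in this notation.

\subsection{Estimates for the phase}
The estimates here hold for every system in the fibre. For $a=w_1\cdots w_q$ with $w_l\in\mc W$ and $t=|a|\le n$, put
\[
\Phi=\xi\cdot g_{u_0a},\qquad \mc N_a(y)=|D\Phi(y)|+|D^2\Phi(y)|,\qquad \mc N(a)=\mc N_a(p).
\]
The lower bound in the next lemma is where we use that the dimension is two.

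\begin{lemma}\label{phase}
For all $y\in U$,
\[
\mc N(a)\lesssim\mc N_a(y)\lesssim\mc N(a),\qquad |D^3\Phi(y)|\lesssim\mc N(a),\qquad \mc N(a)\gtrsim|\xi|e^{-2\chi_1t}.
\]
\end{lemma}
\begin{proof}
Let $\chi_*=\min\{\chi_2,2\chi_1\}$ and fix a unit $\zeta\in\mc C$. Let $\Phi_l=\xi\cdot g_{u_0w_1\cdots w_l}$. Its derivatives will be evaluated at $g_{w_{l+1}\cdots w_q}(y)$.

If a matrix $A$ has singular values $s_1\ge s_2$ and a unit vector $\zeta'$ satisfies $|A\zeta'|\ge cs_1$, then the singular value decomposition gives
\[
|A^T\xi|\le3c^{-1}\big(|\xi\cdot A\zeta'|+s_2|\xi|\big).
\]
Apply this to the derivative of $g_{u_0w_1\cdots w_l}$, with $\zeta'$ the direction of $Dg_{w_{l+1}\cdots w_q}(y)\zeta$. By (S1),
\[
|D\Phi_l|\lesssim R_l:=e^{\chi_1(t-lN)}|D\Phi(y)|+|\xi|e^{-\chi_*lN}.
\]
For $j=2,3$, the chain rule expresses $D^j\Phi_l$ as the pull-back of $D^j\Phi_{l-1}$ by $Dg_{w_l}$, plus a term bounded by a constant times the lower order derivatives of $\Phi_{l-1}$. Iterating,
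\[
|D^j\Phi_l|\lesssim|\xi|e^{-2\chi_1lN}+\sum_{l'<l}e^{-2\chi_1(l-l')N}\max_{1\le j'<j}|D^{j'}\Phi_{l'}|.
\]
Since $e^{-2\chi_1(l-l')N}R_{l'}\le R_l$, we get $|D^j\Phi_l|\lesssim R_l$, first for $j=2$ and then for $j=3$. Thus
\begin{equation}\label{upperjet}
|D^2\Phi(y)|+|D^3\Phi(y)|\lesssim|D\Phi(y)|+|\xi|e^{-\chi_*t}.
\end{equation}

We claim that
\begin{equation}\label{lowerjet}
\mc N_a(y)\gtrsim|\xi|e^{-\chi_*t}.
\end{equation}
If $\chi_2\le2\chi_1+10\delta$, this follows from $|D\Phi|\gtrsim|\xi|e^{-\chi_2t}$. Otherwise, let $\gamma(\tau)=g_{u_0a}(y+\tau\zeta)$. The matrix with columns $\gamma'(0),\gamma''(0)$ has norm $\lesssim e^{-\chi_1t}$, because \eqref{upperjet} holds for all directions of $\xi$. By (S2), its determinant has modulus at least $\kappa_0|\gamma'(0)|^3\gtrsim e^{-3\chi_1t}$. So its smaller singular value is $\gtrsim e^{-2\chi_1t}$, which gives \eqref{lowerjet}.

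By \eqref{upperjet} and \eqref{lowerjet}, $|D^3\Phi|\lesssim\mc N_a$ on $U$, and $\log\mc N_a$ has Lipschitz constant $\lesssim1$. Write $a=a'v$ at a word boundary, with $|v|=C'\delta n+O(N)$. For $C'=C'(L,m)$ large, $g_vU$ is so small that $\mc N_{a'}$ varies on it by a bounded factor. Composition with one map $g_i$ changes the size of a $2$-jet by a factor bounded in terms of $L$. So $\mc N_a(y)$ and $\mc N_{a'}(g_vy)$ agree up to $e^{C\delta n}$, and hence $\mc N_a(y)\lesssim\mc N_a(y')$ for all $y,y'\in U$. If $a$ is too short for this splitting, then $\mc N_a$ agrees with $|\xi|$ up to $e^{C\delta n}$, with the same conclusion.
\end{proof}

For $a\in\mc T_j$ define
\[
\Theta(a)=\begin{cases}|\xi|^{-2}&\text{if }\chi_2t_j\le\log|\xi|-4\delta n,\\ \mc N(a)^{-\beta/2}&\text{otherwise.}\end{cases}
\]
If $j=J$, then by the choice of $J$ we are in the second case and $\mc N(a)\le1$, so $\Theta(a)\ge1$.

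\begin{lemma}\label{osc}
Let $a\in\mc T_j$ with $j\le J$. Write $u_0a=ui'$ with $i'$ a symbol, and put $\Psi=\xi\cdot g_u$. If $y_0$ is within $O(\epsilon)$ of $g_{i'}U'$, then
\begin{align}
\Big|\int\ee(\Psi(y_0+\epsilon b))\varrho(b_1)\varrho(b_2)\,db\Big|&\lesssim\Theta(a),\label{osc1}\\
\int_{|b|=O(1)}|D\Psi(y_0+\epsilon b)|^{-\beta}\,db&\lesssim\mc N(a)^{-\beta}.\label{osc2}
\end{align}
\end{lemma}
\begin{proof}
The points $y_0+\epsilon b$ lie in $g_{i'}U$, where $\Psi=\Phi\circ g_{i'}^{-1}$. So lemma \ref{phase} holds for $\Psi$. Cut the domain into squares of side $e^{-C'\delta n}$, with $C'=C'(L,m)$ large. On each square there is a unit vector $\zeta$ such that either $|\partial_\zeta\Psi|\gtrsim\mc N(a)$ throughout, or $|\partial^2_\zeta\Psi|\gtrsim\mc N(a)$ throughout.

Integrating along lines parallel to $\zeta$ gives \eqref{osc2}, since $\beta<1$. On the same lines, use one integration by parts in the first case and van der Corput's lemma in the second. The latter \cite[Ch.~VIII]{St} states that if $|\psi''|\ge\lambda$ on an interval, then $|\int\ee(\psi)\phi|\le C\lambda^{-1/2}(\|\phi\|_\infty+\|\phi'\|_1)$. We find that the integral in \eqref{osc1} is $\lesssim\min\{1,\mc N(a)^{-1/2}\}\le\mc N(a)^{-\beta/2}$.

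Now suppose $\chi_2t_j\le\log|\xi|-4\delta n$. By \eqref{rates}, $\|Dg_w^{-1}\|\le e^{(\chi_2+2\delta)N}$ on $g_wU$ for $w\in\mc W$. By the chain rule and induction on $l$,
\[
\|D^lg_u^{-1}\|\le C_l\,e^{l(\chi_2+2\delta)t_j}
\]
on $g_{u_0a}U$. Change variables to $y=g_u(y_0+\epsilon b)$. The phase becomes $\xi\cdot y$. The amplitude is smooth and compactly supported in $D$, and its derivatives of order $l$ are $O_l(T^{l+2})$, where $T=e^{\chi_2t_j+3\delta n}\le e^{-\delta n}|\xi|$. Integrating by parts sufficiently often bounds the integral by $|\xi|^{-2}$.
\end{proof}

\subsection{Estimates for the moments}
All expectations and norms are conditional on the fibre. Define the square functions
\[
Q_j=\sum_{a\in\mc T_j}\nu(a)^2\Theta(a)^2,\qquad 0\le j\le J.
\]

\begin{lemma}\label{cancel}
For each $k$, $\|X(\xi)\|_{2k}^2\lesssim\max_j\|Q_j\|_k$.
\end{lemma}
\begin{proof}
Expand $|X|^{2k}$ as a sum over $(a^1,\dots,a^{2k})\in\mc T_J^{2k}$. Call a block of $a^l$ \emph{lonely} if it differs from the block of the same level in every other $a^{l'}$. Let $\tilde a^l$ be the part of $a^l$ before its first lonely block, or all of $a^l$ if there is none.

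By lemma \ref{marker}, each first lonely block occurs exactly once among the sequences $u_0a^lw_0^\infty$ and $u_0\tilde a^lw_0^\infty$, $1\le l\le 2k$. By lemma \ref{fresh}, its attached polynomial affects only the point $g_{u_0a^l}(p)$ of its own sequence, and affects none of the numbers $\Theta(\tilde a^{l'})$. Integrate over the constant coefficients of these polynomials. The integral factorises, and by \eqref{jet} each factor is of the form \eqref{osc1}, or its conjugate, for the system in which these polynomials vanish. Words without a lonely block contribute a factor of modulus $1\le\Theta(a^l)$. Hence
\begin{equation}\label{tuples}
\mathbb E|X|^{2k}\le e^{2kC\delta n}\,\mathbb E\sum_{a^1,\dots,a^{2k}}\prod_l\nu(a^l)\Theta(\tilde a^l).
\end{equation}

At each level, the coincidences between blocks define a partition of $\{1,\dots,2k\}$. There are at most $(2k)^{2kJ}$ choices for these partitions. Fix one choice; it determines the levels $j_l$ with $\tilde a^l\in\mc T_{j_l}$. Introduce a summation variable for each class at each level, and drop the requirement that different classes carry different blocks. Sum first over the singleton classes. These appear only through the weights $\nu$, which sum to $1$.

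Each remaining variable appears in at least two of the $2k$ factors. A sum of this kind is at most the product of the $\ell^2$ norms of the factors. This is a case of Finner's inequality \cite{Fi}, and follows by applying Cauchy--Schwarz to one variable at a time. The $l$th factor is $\nu(\tilde a^l)\Theta(\tilde a^l)$ times probability weights in further variables, so its $\ell^2$ norm is at most $Q_{j_l}^{1/2}$. By H\"older's inequality, $\mathbb E\prod_lQ_{j_l}^{1/2}\le\max_j\mathbb EQ_j^k$. Since $(2k)^J=e^{o(n)}$, the lemma follows from \eqref{tuples}.
\end{proof}

\begin{lemma}\label{frostman}
For each $k$ and $j\le J$,
\[
\Big\|\sum_{a\in\mc T_j}\nu(a)\mc N(a)^{-\beta}\Big\|_k\lesssim|\xi|^{-\beta}e^{\beta\chi_1t_j}.
\]
\end{lemma}
\begin{proof}
Expand the $k$th power as a sum over $(a^1,\dots,a^k)$, and fix $a^1,\dots,a^{k-1}$. Write $a^k=a'v$, where $a'\in\mc T_{j'}$ is the longest initial part each of whose blocks appears in one of the earlier words. By \eqref{mass}, the words $a^k$ with a given $j'$ have total mass at most $k^Je^{-ht_{j'}+O(J^2)}\lesssim e^{-ht_{j'}}$.

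Suppose $v$ is not empty. Its first block occurs exactly once in the sequences $u_0a^lw_0^\infty$, so the attached polynomial does not affect $\mc N(a^l)$ for $l<k$. Fix a unit $\zeta\in\mc C$. The vector $\zeta'=Dg_v(p)\zeta$ is also unaffected, and $|\zeta'|\gtrsim e^{-\chi_1(t_j-t_{j'})}$. Let $\Psi$ be as in lemma \ref{osc}, for the word $a'$ and the system $G^0$. By \eqref{jet},
\[
\mc N(a^k)\ge|D\Psi(y_0+\epsilon b)(A_0+\epsilon B)\zeta'|.
\]
Integrate over $B$ using \eqref{spread}, then over $b$ using \eqref{osc2}, and apply the lower bound of lemma \ref{phase} to $a'$. The conditional expectation of $\mc N(a^k)^{-\beta}$ is
\[
\lesssim|\xi|^{-\beta}e^{2\beta\chi_1t_{j'}}e^{\beta\chi_1(t_j-t_{j'})}=|\xi|^{-\beta}e^{\beta\chi_1t_j}e^{\beta\chi_1t_{j'}}.
\]
If $v$ is empty, the same bound holds pointwise by lemma \ref{phase}.

Since $\beta\chi_1\le h$, the last factor is cancelled by the mass $e^{-ht_{j'}}$. So the sum over $a^k$ contributes a factor $\lesssim|\xi|^{-\beta}e^{\beta\chi_1t_j}$. Repeat for $a^{k-1},\dots,a^1$.
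\end{proof}

\begin{proof}[Proof of proposition \ref{decay}]
If $\chi_2t_j\le\log|\xi|-4\delta n$, then $Q_j\le|\xi|^{-4}$. Otherwise, \eqref{mass} and lemma \ref{frostman} give
\[
\|Q_j\|_k\lesssim|\xi|^{-\beta}e^{-(h-\beta\chi_1)t_j}\lesssim|\xi|^{-\beta-(h-\beta\chi_1)/\chi_2}=|\xi|^{-s}.
\]
By lemma \ref{cancel} and Markov's inequality, there is $C=C(L,m)$ such that, for each $k$ and all large $J$,
\[
|X(\xi)|\le e^{C\delta n}\max\{|\xi|^{-s/2},|\xi|^{-2}\}
\]
outside an event of probability at most $e^{-2k\delta n}$. We may use $|\xi|^{-s/2}$ alone on the right, since comparing the areas of the disjoint sets $g_wU\subset U$ gives $h\le\chi_1+\chi_2+\delta$, and so $s\le4$.

The frequencies belonging to a given $J$ have a net of mesh $O(|\xi|^{-2})$ with $e^{O(n)}$ points, and $X$ is $2\pi$-Lipschitz. There are $e^{o(n)}$ choices of $(q_1,\dots,q_J)$. For large $k$, the total probability of failure is therefore summable in $J$. Apply Borel--Cantelli, and recall that $n\asymp\log|\xi|$.
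\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Almost every $G$ satisfies lemmas \ref{hyp}--\ref{bend}, and satisfies proposition \ref{decay} for each of the countably many schemes with $G\in\mc H$. Fix such a $G$, and fix $L$ with $G\in\mc G_L$. Let $\int\varphi\,d\mu=\alpha$ and $h_\mu>0$, and take a scheme from lemma \ref{scheme}. Choose $\lambda\in[0,1]$ so that $\lambda\nu_++(1-\lambda)\nu_-$ gives $\varphi$ integral $\alpha$, and put $q_j=[\lambda j^2]$. Then $F$ is a compact subset of $X(\varphi,\alpha)$, and
\[
\dim_FX(\varphi,\alpha)\ge\min\{2,s-2C\delta\}.
\]
Since $C$ does not depend on the scheme, $\dim_FX(\varphi,\alpha)\ge\dim_L\mu$. Together with the upper bound and $\dim_F\le\dim_H$, this proves \eqref{vp}.
\end{proof}

\section{Application to Projections and Sums}\label{appl}

Marstrand's theorem describes the projections of a set in almost every direction. For our level sets there are no exceptional directions.

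\begin{corollary}
Let $G$, $\varphi$ and $\alpha$ be as in theorem \ref{main}, and let $s$ be the value of \eqref{vp}.
\begin{enumerate}
\item Every orthogonal projection of $X(\varphi,\alpha)$ onto a line has Hausdorff dimension $\min\{1,s\}$, and has positive length if $s>1$.
\item For every non-empty Borel set $E\subset\IR^2$, the sum $X(\varphi,\alpha)+E$ has Hausdorff dimension at least $\min\{2,s+\dim_HE\}$, and has positive area if $s+\dim_HE>2$.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume $s>0$. For $s'<s$, take $\nu$ on $X(\varphi,\alpha)$ with $\widehat\nu(\xi)=O(|\xi|^{-s'/2})$. The Fourier transform of a projection of $\nu$ is the restriction of $\widehat\nu$ to a line. So the projection has finite $t$-energy for $t<\min\{1,s'\}$, and has an $L^2$ density if $s'>1$.

For (2), suppose $\nu'$ is a measure on $E$ with finite $t$-energy. Then
\[
\int_{|\xi|>1}|\widehat{\nu*\nu'}(\xi)|^2\,|\xi|^{s'+t-2}\,d\xi<\infty .
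\]
Both claims follow from Frostman's lemma and the Fourier formula for energy \cite{Ma}. If $\dim_HE=0$, part (2) is immediate.
\end{proof}

\section{A Counterexample in Higher Dimensions}\label{higher}

Systems on the closed unit ball $D\subset\IR^d$ are defined as in \S\ref{prelim}. When $d\ge3$, a thin curved cylinder lies very close to its osculating plane, and no perturbation can prevent this.

\begin{theorem}
For each $d\ge3$ there is a non-empty open set of systems in $\IR^d$ for which $\dim_H\Lambda>0$ and every Borel set $E\subset\Lambda$ satisfies $\dim_FE\le\frac34\dim_HE$. In particular, neither $\Lambda$ nor any level set of positive dimension is a Salem set.
\end{theorem}
\begin{proof}
Write $y=(y_1,y')\in\IR\times\IR^{d-1}$. Consider pairs of maps within $\epsilon$, in the $C^3$ norm, of
\[
y\mapsto(y_1/3\pm1/2,\ y'/81).
\]
Extend them to maps of $\IR^d$ which are within $O(\epsilon)$ of the affine maps.

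The affine maps multiply the $l$th derivative of a graph $y'=q(y_1)$ by $3^{l-4}$. So for small $\epsilon$, our maps preserve the class of graphs over $\IR$ with $|q'|,|q''|,|q'''|\le1$. They also multiply the vertical distance from a point to such a graph by at most $3^{-4}+O(\epsilon)$. Thus, for $|w|=n$, the set $g_wD$ lies within $27^{-n}$ of such a graph. Its diameter is at most $2\lambda_+^n$, where $\lambda_+=1/3+O(\epsilon)$ is at least $1/3$. By Taylor's theorem, $g_wD$ lies within $O(\lambda_+^{3n})$ of a parabola, and hence of a hyperplane, because $d\ge3$.

The difference of two points in different first level cylinders lies in the cone $|y'|\le|y_1|$, and the maps preserve this property of differences. So distinct cylinders of length $n$ are at least $c\lambda_-^n$ apart, where $\lambda_-=1/3-O(\epsilon)$. It follows that $0<\dim_H\Lambda<1$.

Suppose $\nu$ is carried by $E$ and $\widehat\nu(\xi)=O(|\xi|^{-s/2})$ with $s<2$. Project onto the normal of a hyperplane and test against the Fej\'er kernel. This shows that a slab of width $\tau$ has mass $O(\tau^{s/2})$. So each cylinder of length $n$ has mass $O(\lambda_+^{3ns/2})$. The mass distribution principle gives
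\[
\dim_HE\ge\frac{3s}{2}\cdot\frac{\log\lambda_+}{\log\lambda_-}\ge\frac{4s}3
\]
for small $\epsilon$. Since $\dim_HE<1$, this also rules out decay with $s\ge2$, and the theorem follows.
\end{proof}

\end{document}
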